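\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\out}{\mathrm{out}}
\newcommand{\inn}{\mathrm{in}}
\newcommand{\ext}{\mathrm{ext}}
\newcommand{\base}{\mathrm{base}}

\title{Approximating Minimum Hypergraph Bisection within $n^{0.27}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum Bisection has a logarithmic approximation in graphs, but it is much less well understood in hypergraphs. R\"acke, Schwartz and Stotz gave an $\tO(\sqrt n)$-approximation in 2018 and showed that cut trees, the tool behind the graph result, cannot do better. They also ruled out a ratio of $O(n^{1/4-\eps})$ under the Dense versus Random conjecture.

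In this paper we break the $\sqrt n$ barrier. For every constant $\eps>0$ we give a randomized polynomial-time $O(n^{(6-\sqrt2)/17+\eps})\le O(n^{0.269753+\eps})$-approximation. The hyperedges may have arbitrary sizes and weights, the balance is exact, and the same ratio holds for every prescribed size of the two sides. The algorithm builds on two ideas developed for Minimum $p$-Union and Densest $k$-Subhypergraph: computing sets of minimum expansion, and setting aside high degrees before passing to a neighborhood.
\end{abstract}

\section{Introduction}

In the \emph{Minimum Hypergraph Bisection} problem we are given a hypergraph on $n$ vertices. The goal is to split the vertices into two equal halves while minimizing the weight of the hyperedges that meet both. It is the basic form of hypergraph partitioning, which is used in circuit layout and in distributing sparse computations among processors.

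In graphs the problem has an $O(\log n)$-approximation~\cite{Rac}. If the halves need only be roughly equal, hypergraphs are no harder in this respect. Exact balance changes the picture. A cut hyperedge is paid for once, however many of its vertices lie on each side. Moving a prescribed number of vertices across a cut therefore contains the \emph{Minimum $p$-Union} problem (M$p$U): choose $p$ sets from a family so as to minimize their union.

R\"acke, Schwartz and Stotz~\cite{RSS} gave an $\tO(\sqrt n)$-approximation, and showed that $O(n^{1/4-\eps})$ is impossible under the Dense versus Random conjecture of~\cite{CDM}. They also showed that tree cut sparsifiers cannot improve their ratio. To our knowledge it is still the best published one. Is $\sqrt n$ a barrier for the problem, or only for trees?

\subsection{Our Results}

We show that it is not a barrier for the problem.

\begin{theorem}\label{thm:bis}
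For every constant $\eps>0$, Minimum Hypergraph Bisection has a randomized polynomial-time $O(n^{(6-\sqrt2)/17+\eps})\le O(n^{0.269753+\eps})$-approximation.
\end{theorem}

This is a special case of the following statement.

\begin{theorem}\label{thm:main}
For every constant $\eps>0$ there is a randomized polynomial-time algorithm with the following guarantee. Given a weighted hypergraph on $n$ vertices and an integer $0\le s\le n$, it returns a set of exactly $s$ vertices. With high probability, the cut of this set is within a factor $O(n^{(6-\sqrt2)/17+\eps})$ of the lightest cut of any set of $s$ vertices.
\end{theorem}

We do not reach the conjectured lower bound $n^{1/4}$. However, the part of our algorithm that enforces the exact size loses only $\tO(n^{1/4})$. The larger exponent comes from one subroutine, Lemma~\ref{lem:oracle}, in which sizes are approximate.

Our starting point is the work of Chlamt\'a\v{c}, Dinitz, Konrad, Kortsarz and Rabanca~\cite{CDKKR}. Their M$p$U algorithm repeatedly computes a set of minimum expansion, with no size constraint. We use such sets to turn cuts into unions: after a suitable decomposition, the optimum \emph{touches} little more weight of the removed hyperedges than it \emph{cuts}. Their algorithms for $3$-uniform hypergraphs set aside the highest degrees and then work in the neighborhood of one vertex, which has become small. We apply this idea to the incidence structure of the removed hyperedges, in two ways.

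Large pieces of the optimum are few, so we can group them by neighborhoods and choose among them by dynamic programming. Small pieces are nearly interchangeable. It is enough to find cheap small pieces of sufficient total size, and then to correct the size with a few others.

\subsection{Related Work}

Feige and Krauthgamer~\cite{FK} gave the first polylogarithmic approximation for graph bisection, and R\"acke~\cite{Rac} improved it to $O(\log n)$. Louis and Makarychev~\cite{LM} gave an $O(\sqrt{\log n})$-approximation for hypergraph expansion. The closest earlier work is~\cite{RSS}, and our first step (Lemma~\ref{lem:small}) is theirs.

For M$p$U with $m$ sets, \cite{CDKKR} gave an $O(\sqrt m)$-approximation, and Chlamt\'a\v{c}, Dinitz and Makarychev~\cite{CDM} gave $O(m^{1/4+\eps})$. We do not use the latter as a black box, because the optimum may take only part of each of our pieces. The hair and backbone steps of Section~\ref{sec:oracle} are adapted from that paper and from Bhaskara et al.~\cite{BCCFV}.

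We borrow several other ideas. Removing high-degree elements once for each scale of set sizes appears in work on Red-Blue Set Cover~\cite{CMV}. Grouping sets by a sampled element is a form of min-wise hashing~\cite{Bro}. Lemmas~\ref{lem:parts} and~\ref{lem:tree} are in the spirit of trimmed and boundary-linked expander decompositions~\cite{SW,GRST} and of unbreakable decompositions~\cite{CLPPS}. Lemma~\ref{lem:prox} is the one-dimensional case of the proximity argument of Eisenbrand and Weismantel~\cite{EW}.

\subsection{Organization}

Section~\ref{sec:prelim} sets up expander decompositions and \emph{catalogues}, the structures on which we run dynamic programs. Section~\ref{sec:unions} passes from cuts to unions. Section~\ref{sec:cat} builds a catalogue that handles the large pieces, and Section~\ref{sec:oracle} finds cheap sets of approximately the right size. We combine these in Section~\ref{sec:exact} and end with open problems in Section~\ref{sec:open}.

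\section{Preliminaries and Notation}\label{sec:prelim}

The input is a hypergraph $H=(V,E)$ with positive rational weights $w$ on its hyperedges, which we call edges from now on. We assume that $n=|V|$ is large, and put $L=\lceil\log_2n\rceil+1$. We write $a\lesssim b$ or $a=\tO(b)$ if $a\le b\log^{O(1)}n$. For $A\subseteq V$, let $|S|_A=|S\cap A|$.

For $U\subseteq V$, the hypergraph $H[U]$ consists of the edges contained in $U$. A set $S$ \emph{cuts} an edge if it contains some but not all of its vertices. Let $\partial_U(S)$ be the set of edges of $H[U]$ that $S$ cuts, and let $\delta_U(S)$ be their weight. The function $\delta_U$ is symmetric and submodular. In particular,
\[
\delta_U(S\cap S')\le\delta_U(S)+\delta_U(S'),\qquad
\delta_U(S\setminus S')+\delta_U(S'\setminus S)\le\delta_U(S)+\delta_U(S').
\]
If $U_1,U_2,\dots$ are disjoint subsets of $U$, then $\sum_i\delta_{U_i}(S)\le\delta_U(S)$.

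We use two known algorithms. Submodular functions can be minimized in polynomial time~\cite{GLS}. Also, for any $A$, the minimum of $\delta_U(S)/\min\{|S|_A,|U\setminus S|_A\}$ over $S\subseteq U$ can be approximated within $\alpha=\log^{O(1)}n$ in randomized polynomial time. This is hypergraph sparsest cut with unit demands between the vertices of $A\cap U$~\cite[Theorem 2.25]{Lou}.

Randomized subroutines are repeated until their failure probability is $2^{-n}$, and we assume that they succeed. To \emph{guess} a value is to try all of polynomially many possibilities. A positive cut weight can be guessed up to a factor of two.

\subsection{Minimum Expansion and Expander Decompositions}

The next definition and two lemmas refer to a set $A$, which is $V$ unless we say otherwise.

\begin{definition}
An edge of $H[U]$ \emph{crosses} a partition of $U$ if no member contains it. The partition is \emph{$\phi$-charged} if, for every $M\subseteq V$, the crossing edges that meet $M$ have weight $\lesssim\phi|M\cap U|_A+\delta_U(M)$.
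\end{definition}

The crossing edges that $M$ cuts weigh at most $\delta_U(M)$, so only those contained in $M$ need attention. Suppose that we perform $O(L)$ rounds, each refining some members by $\phi$-charged partitions. The result is again $\phi$-charged, with a further factor $O(L)$ in the bound.

\begin{lemma}\label{lem:minexp}
Let $\psi$ be a nondecreasing set function. Suppose that $T\subseteq U$ minimizes $\delta_U(T')+\psi(T')-\phi|T'|_A$ among its own subsets $T'$. Then for every $M$, the edges of $\partial_U(T)$ contained in $M$ weigh at most $\phi|M\cap T|_A+\delta_T(M)$. Hence any disjoint family of such sets, together with the rest of $U$, is a $\phi$-charged partition.
\end{lemma}
\begin{proof}
Comparing $T$ with $T\setminus M$ gives $\delta_U(T)\le\delta_U(T\setminus M)+\phi|M\cap T|_A$. Every edge of $\partial_U(T\setminus M)$ either belongs to $\partial_T(M)$, or belongs to $\partial_U(T)$ and is not contained in $M$. Substituting this and rearranging gives the claim.
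\end{proof}

A set $Q$ is a \emph{$\phi$-expander} if $\delta_Q(S)\ge\phi\min\{|S|_A,|Q\setminus S|_A\}$ for all $S\subseteq Q$.

\begin{lemma}\label{lem:exp}
Given $U$ and $\phi>0$, we can compute a $\phi$-charged partition of $U$ into $\phi$-expanders.
\end{lemma}
\begin{proof}
Start with $\{U\}$ and run the sparsest cut algorithm on a member $Q$. If it finds no cut of ratio below $\alpha\phi$, then $Q$ is a $\phi$-expander. Otherwise let $S$ be the side with smaller $|S|_A$, and let $T\subseteq S$ minimize $\delta_Q(T)-\alpha\phi|T|_A$. The minimum is negative, so $|T|_A>0$. Split $Q$ into $T$ and $Q\setminus T$, and continue.

The sets $T$ containing a given vertex are nested, and $|T|_A$ at least halves from one to the next. So each vertex, and each edge, lies in at most $L$ of them. Now sum the bound of Lemma~\ref{lem:minexp} over all splits.
\end{proof}

\begin{lemma}[cf.~\cite{RSS}]\label{lem:small}
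Given $U$, $B>0$ and $k\ge1$, we can partition $U$ so that the crossing edges weigh $\lesssim B|U|/k$ and the following holds. If $\delta_U(M)\le B$, then $\min\{|Q\cap M|,|Q\setminus M|\}\le k$ for every member $Q$.
\end{lemma}
\begin{proof}
Use Lemma~\ref{lem:exp} with $\phi=B/k$. The weight bound is the charging inequality for the set $U$ itself.
\end{proof}

\subsection{Catalogues}

A \emph{catalogue} on a ground set $U$ describes a family of \emph{entries} $(S,c)$, where $S\subseteq U$ and $c\ge0$ is the \emph{price}. It is an expression of polynomial size, possibly with shared subexpressions, built by three rules.
\begin{itemize}
\item An \emph{atom} has a single entry.
\item A \emph{choice} between catalogues on the same ground set has the entries of all of them.
\item A \emph{product} of catalogues on disjoint ground sets takes one entry from each, forms the union of the sets, and adds the prices.
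\end{itemize}
Dynamic programming finds the cheapest entry of each size.

By editing the atoms, we can complement every entry. In the same way we can replace every entry $(S,c)$ by $(S\cap K,\,a_1c+a_2|S|+a_3)$, for a fixed set $K$ and numbers $a_i\ge0$. We can also discard all entries with $|S|\ge h$, by keeping one copy of each subexpression for each size. Constructions will be nested only to constant depth, so all catalogues have polynomial size.

A catalogue on $U$ has \emph{ratio} $\rho$ if every entry has $c\ge\delta_U(S)$, and every $M\subseteq U$ has an entry of price at most $\rho\,\delta_U(M)$.

\begin{lemma}\label{lem:base}
We can build a catalogue on $U$ of ratio $2|U|$.
\end{lemma}
\begin{proof}
Fix $\tau\ge0$ and start with the single class $U$. While some cut of $H[U]$ of weight at most $\tau$ splits a class, refine all classes by that cut. Fewer than $|U|$ cuts are used, so every union of classes has cut at most $\tau|U|$. Offer every union of classes at this price. Every $M$ with $\delta_U(M)\le\tau$ is such a union. Take the choice over all guesses of $\tau$, including $0$.
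\end{proof}

The case $\tau=0$ handles all cuts of weight zero. We include it whenever we guess a cut weight, and from now on consider only positive guesses.

\section{From Cuts to Unions}\label{sec:unions}

Fix $U\subseteq V$, $B>0$ and $1\le k\le n$. A \emph{candidate} is a set $M\subseteq U$ with $|M|\le k$ and $\delta_U(M)\le B$. Given disjoint subsets of $U$ called \emph{blocks}, let $F$ be the set of edges of $H[U]$ contained in no block. Let $\out(S)$ be the weight of the edges of $F$ that meet $S$.

\begin{lemma}\label{lem:blocks}
We can compute blocks of size at most $2k$, and a number $\beta$ with $B\le\beta\lesssim B$, such that $\out(T)\le\beta$ for every block $T$. Moreover, every candidate $M$ is covered by the blocks and has $\out(M)\le\beta$.
\end{lemma}
\begin{proof}
We maintain a partition of $U$ into blocks and \emph{active} sets, starting with the single active set $U$. There is a round for each $i\ge0$ with $k_i=k/2^i\ge1$. Put $\phi_i=8B/k_i$, and let $\beta_0\lesssim B$ be the bound specified below.

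In round $i$, split each active set into $\phi_i$-expanders by Lemma~\ref{lem:exp}. For each resulting $Q$ with $|Q|\le2k_i$, find $T\subseteq Q$ minimizing
\[
\delta_Q(T)+\frac{\phi_i|Q|}{8\beta_0}\,\ext(T)-\phi_i|T|,
\]
where $\ext(T)$ is the weight of the edges of $\partial_U(Q)$ that meet $T$. Make $T$ a block, and keep $Q\setminus T$ active. The minimum is at most $0$, so $\ext(T)\le8\beta_0$ and $\delta_Q(T)\le\phi_i|Q|\le16B$. Hence $\out(T)\le\beta:=8\beta_0+16B$.

Fix a candidate $M$. We show by induction that at most $k_i$ of its vertices are active at the start of round $i$. Given this, Lemmas~\ref{lem:minexp} and~\ref{lem:exp} show that the edges which meet $M$ and first cross the partition in round $i$ weigh $\lesssim\phi_ik_i+B=9B$. We take $\beta_0$ to be $L$ times this bound. Thus $\ext(M\cap Q)\le\beta_0$ for every expander $Q$ of round $i$.

If $|M\cap Q|\le|Q|/2$, then $|M\cap Q|\le\delta_Q(M)/\phi_i$. Otherwise $|Q|<2k_i$ and $|Q\setminus M|\le\delta_Q(M)/\phi_i$. In that case, comparing $T$ with $M\cap Q$ gives
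\[
|Q\setminus T|\le|Q\setminus M|+\frac{|Q|}8+\frac{\delta_Q(M)}{\phi_i}\le\frac{2\delta_Q(M)}{\phi_i}+\frac{|M\cap Q|}4 .
\]
Summing over $Q$, at most $2B/\phi_i+k_i/4=k_i/2$ vertices of $M$ stay active. After the last round none does, so $M$ is covered by the blocks and $\out(M)\le\beta_0$.
\end{proof}

The edges of $F$ now behave like the elements of an M$p$U instance: we can afford to pay for all those that a solution meets. The next lemma gives a catalogue for such unions. It tolerates sets that lie slightly outside the optimal union.

\begin{lemma}\label{lem:union}
Let $f\ge1$, and let $I$ be a set of at most $\min\{f^3,n\}$ items, each with a set $N_i$ of edges of weight at most $\beta$. We can build a catalogue on $I$ in which every entry $(J,c)$ has $c\ge w(\bigcup_{i\in J}N_i)$. For every $J\subseteq I$ and every edge set $R$ with $w(R)\le\beta$, it has an entry for $J$ of price
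\[
\lesssim f\beta+\sum_{i\in J}w(N_i\setminus R).
\]
\end{lemma}
\begin{proof}
We first describe a procedure $\textsc{Group}(C,r,b)$, where $r\le b$ and the items of $C$ have current sets of weight at most $r$. It has stages $t=0,\dots,L-1$. Put $r_t=r/2^t$. In stage $t$ the remaining items have sets of weight at most $r_t$, and we do the following.
\begin{enumerate}
\item Buy every edge that lies in at least $|C|r_t/b$ of these sets, and delete it from them. This costs at most $b$.
\item Items whose sets now weigh at most $r_t/2$ remain for the next stage. The others retire, and their sets are frozen.
\item Sample each edge $e$ independently with probability $\min\{1,4Lw(e)/r_t\}$. Each retiring item whose set contains a sampled edge joins the \emph{group} of one such edge.
\end{enumerate}
A group formed in stage $t$ has \emph{radius} $r_t$, and has fewer than $|C|r_t/b$ items. Finally, buy the sets of all ungrouped items. Such an item either remained to the end, and has weight at most $r/n$, or was missed by the sample, which has probability at most $1/n$. So the expected cost of all purchases is $\lesssim b$.

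Run $\textsc{Group}(I,\beta,f\beta)$. A group of radius $r$ has at most $f^2r/\beta$ items. On each such group $C$, run $\textsc{Group}(C,r,fr)$. A subgroup of radius $r'$ has at most $fr'/\beta$ items, so its sets have total weight at most $fr'^2/\beta$.

The catalogue always pays for the purchases of the first call. Each group is then either closed or open. In a closed group we may select any items, paying the radius for each. For an open group we pay for the purchases of its call, and each of its subgroups is again closed or open. An open subgroup costs $fr'^2/\beta$, and its items are free. Ungrouped items are free once the purchases of their call are paid for. Every entry thus pays for its whole union.

Given $J$ and $R$, open exactly the groups and subgroups whose edge is in $R$. In one call, the expected number of these with radius $r$ is $\lesssim\beta/r$. So an open group of radius $r$ has expected cost
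\[
\lesssim fr+\sum_{r'\le r}\frac{\beta}{r'}\cdot\frac{fr'^2}{\beta}\lesssim fr,
\]
and all open groups together cost $\lesssim f\beta$ in expectation. An item $i$ that retires at radius $r$ joins a closed group or subgroup with probability at most $4Lw(N_i\setminus R)/r$, and it then pays $r$. This proves the bound in expectation.

For each $J$, fix the $R$ that gives the smallest bound. By Markov's inequality and a union bound over $J$, a choice between $2n$ independent copies works for every $J$ with probability at least $1-2^{-n}$.
\end{proof}

\section{A Catalogue for Cuts}\label{sec:cat}

We keep the notation of Section~\ref{sec:unions}. Fix $1\le h\le f$ with $|U|\le hf^3$ and $k\le hf^2$, and put
\[
\tau=B/f,\qquad\phi=4\tau/h.
\]
Note that $\phi k\le4fB$.

\subsection{Overview of our Construction}

We split the blocks into \emph{parts}. A part is \emph{large} if it has at least $h$ vertices, and \emph{small} otherwise. We collect the large parts into at most $f^3$ items, so that a candidate treats all but $\tO(f)$ items consistently: it takes most of every part of the item, or very little of the item. Lemma~\ref{lem:union} pays for the edges of $F$ at items of the first kind, and the exceptional items are paid for separately. What is left consists of pieces with fewer than $h$ vertices. We mark these pieces and postpone paying for their edges of $F$. When $h=1$, nothing is left.

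\subsection{Decomposing the Blocks}

\begin{lemma}\label{lem:parts}
Let $K$ be a subset of a block. We can compute a $\phi$-charged partition of $K$ into parts with the following property. For every $M$ there are numbers $e_P$ with $\sum_Pe_P\le L\delta_K(M)$, and a labeling of the parts as \emph{major} or \emph{minor}, such that:
\begin{itemize}
\item if $P$ is minor, then $\phi|P\cap M|\le e_P$;
\item if $P$ is major, then $\phi|P\setminus M|\le e_P$, and the edges of $F$ that meet $P$ but not $M$ weigh at most $20\beta e_P/(\phi|P|)$.
\end{itemize}
\end{lemma}
\begin{proof}
Split $K$ into $\phi$-expanders. For each of them, $Q$, put $\lambda=\phi|Q|/(10\beta)$, and let $P\subseteq Q$ minimize $\delta_Q(P)+\lambda\,\out(P)-\phi|P|$. Make $P$ a part and recurse on $Q\setminus P$. Comparing $P$ with $Q$ gives $|Q\setminus P|\le|Q|/10$. So the recursion has at most $L$ levels, and the partition is $\phi$-charged.

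Put $e_P=\delta_Q(M)$, and call $P$ major if $|M\cap Q|>|Q|/2$. The two size bounds follow from the expansion of $Q$. For major $P$, comparing $P$ with $P\cap M$ gives
\[
\lambda\bigl(\out(P)-\out(P\cap M)\bigr)\le\delta_Q(M)+\phi|P\setminus M|\le2e_P.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:tree}
For each block $T$ we can compute a tree of subsets of $T$, with root $T$ and at most $L$ levels, in which the children of a node are disjoint subsets of it. The \emph{core} of a node $X$, meaning $X$ minus its children, is split into parts by Lemma~\ref{lem:parts}. Moreover:
\begin{enumerate}
\item $\delta_T(X)\le L\tau$ for every node $X$;
\item the parts of all cores form a $\phi$-charged partition of $T$;
\item for distinct large parts $P,P'$ in the core of $X$, and every $W\subseteq X$,
\begin{equation}\label{eq:sep}
\delta_X(W)+\phi|P\setminus W|+\phi|P'\cap W|>\tau.
\end{equation}
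\end{enumerate}
\end{lemma}
\begin{proof}
To process $X$, we maintain disjoint children $Y$ with $|Y|\le|X|/2$ and $\delta_X(Y)\le\tau$. Initially there are none. Split the current core by Lemma~\ref{lem:parts}, and test \eqref{eq:sep} by submodular minimization. If it always holds, stop and recurse on the children.

Otherwise let $W$ violate it. By symmetry we may assume $|W|\le|X|/2$. Since $\tau/\phi=h/4$, the set $W$ contains at least $3h/4$ vertices of the core. For each child $Y$ in turn, either $\delta_X(W\setminus Y)\le\delta_X(W)$ or $\delta_X(Y\setminus W)\le\delta_X(Y)$. Replace $W$ by $W\setminus Y$ in the first case, and $Y$ by $Y\setminus W$ in the second. This preserves the union and increases no cut. Add $W$ as a child. Then replace each child by a subset of it that minimizes $\delta_X(\cdot)-\phi|\cdot|$, which again increases no cut. Discard empty children and repeat.

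Each iteration increases $\sum_Y(\phi|Y|-\delta_X(Y))$ by at least $3\tau-\tau$. So there are at most $2|X|/h$ iterations. The first claim follows from $\delta_T(Y)\le\delta_T(X)+\delta_X(Y)$. The second follows from Lemmas~\ref{lem:minexp} and~\ref{lem:parts}.
\end{proof}

Let $G$ be the set of edges contained in a block but in no part. For $S$ covered by the blocks, let $\inn(S)$ be the weight of the edges of $G$ that meet $S$, plus $\sum_P\delta_P(S)$. Then $\delta_U(S)\le\inn(S)+\out(S)$. By Lemma~\ref{lem:tree},
\begin{equation}\label{eq:in}
\inn(S)\lesssim\phi|S|+\sum_T\delta_T(S).
\end{equation}

Call a vertex $v$ of a large part $P$ \emph{light} if some set $Y_v$ with $v\in Y_v\subseteq P$ has $\delta_P(Y_v)+\phi|Y_v|\le\tau$. We can compute such a set when it exists. For $v$ in a small part, let $Y_v$ be that part. In both cases $|Y_v|<h$.

\subsection{The Construction}

In a \emph{marked} catalogue the entries are triples $(S,Z,c)$ with $Z\subseteq S$, and products take unions of both sets.

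\begin{lemma}\label{lem:marked}
Suppose that we can build a catalogue of ratio $\tO(f)$ on every $X\subseteq U$ with $|X|\le2k$. Then we can build a marked catalogue on $U$ with these properties.
\begin{enumerate}
\item In every entry, $S$ is covered by the blocks and $c\ge\inn(S)+\out(S\setminus Z)$. If $Z$ meets a part $P$, then $Z\cap P=S\cap P$, and this set has fewer than $h$ vertices.
\item Every candidate $M$ has an entry $(M,Z^*,c)$ with $c\lesssim fB$. The set $Z^*$ consists of vertices of small parts and $\tO(fh)$ light vertices.
\end{enumerate}
\end{lemma}
\begin{proof}
For a node $X$, let $\Lambda_X$ be the union of the large parts in its core. The \emph{items} are the nodes with $\Lambda_X\ne\emptyset$, so there are at most $|U|/h\le f^3$ of them. Let $N_X$ be the set of edges of $F$ that meet $\Lambda_X$. Its weight is at most $\beta$.

For an item $X$, take the assumed catalogue on $X$ and replace each entry $(W,c)$ by
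\[
\bigl(W\cap\Lambda_X,\ \tO(c+\tau+\phi|W|)\bigr).
\]
Call the result $\mathcal C_X$. Since $\delta_T(W)\le c+L\tau$, inequality~\eqref{eq:in} lets us fix the hidden factor so that the new price is at least $\inn(W)\ge\inn(W\cap\Lambda_X)$.

Apply Lemma~\ref{lem:union} to the items. In each atom of its catalogue, keep the price and replace every selected item $X$ by $\mathcal C_X$, unmarked. Replace every unselected item by a choice of three options:
\begin{enumerate}
\item[(a)] the empty set, at price $0$;
\item[(b)] an entry of $\mathcal C_X$, unmarked, at an additional price $\beta$;
\item[(c)] an entry of $\mathcal C_X$ with fewer than $h$ vertices, all marked.
\end{enumerate}
For each block $T$, also take the assumed catalogue on $T$. Replace its entry $(W,c)$ by the intersection of $W$ with the small parts, all marked, at price $\tO(c+\phi|W|)\ge\inn(W)$. Our catalogue is the product of all of these. The first property holds by construction.

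Now fix a candidate $M$. For each item let $e_X=\delta_X(M)+\sum_Pe_P$, where the sum is over the parts in the core of $X$. The nodes on one level are disjoint, so $\sum_Xe_X\lesssim B$. Whenever we use $\mathcal C_X$ below, we take the entry that comes from $W=M\cap X$.

If $e_X>\tau$, use option (b). There are $\tO(f)$ such items, and their additional price is $\lesssim fB$.

If $e_X\le\tau$, all large parts in the core have the same label, since otherwise $W=M\cap X$ would violate~\eqref{eq:sep}.

Suppose they are major. Then select $X$. It has $|M\cap\Lambda_X|\ge3h/4$, so at most $2k/h\le2f^2$ items are selected. Let $R$ be the set of edges of $F$ that meet $M$. By Lemma~\ref{lem:parts}, $w(N_X\setminus R)\le5\beta e_X/\tau\lesssim fe_X$. So the price coming from Lemma~\ref{lem:union} is $\lesssim fB$.

Suppose they are minor. Then $|M\cap\Lambda_X|\le e_X/\phi\le h/4$. Use option (a) if this set is empty, and (c) otherwise. Each large part $P$ in the core has $\delta_P(M)+\phi|M\cap P|\le e_X\le\tau$, so the marked vertices are light. Their total number is at most $\sum_Xe_X/\phi\lesssim fh$.

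In all, we use $\mathcal C_X$ for $\tO(f^2)$ items. These entries cost
\[
\lesssim f^2\tau+\sum_X\bigl(f\delta_X(M)+\phi|M\cap X|\bigr)\lesssim fB+\phi k\lesssim fB .
\]
For the small parts of a block $T$, take $W=M\cap T$. The same bound applies to these entries.
\end{proof}

The case $h=1$ supplies the hypothesis of Lemma~\ref{lem:marked} for later use.

\begin{lemma}\label{lem:cube}
For every $X\subseteq V$ we can build a catalogue on $X$ of ratio $\tO(|X|^{1/3})$.
\end{lemma}
\begin{proof}
Put $f=|X|^{1/3}$. By Lemma~\ref{lem:base} we may assume $f\ge2$, and we have ratio $O(f)$ on all sets of size at most $4f$.

Let $k\le f^2$, and suppose that we have ratio $\tO(f)$ on all subsets of $X$ of size at most $2k$. We extend this to every $X'\subseteq X$ of size at most $fk$. For a subset $Q$ of $X'$, apply Lemma~\ref{lem:marked} with $h=1$ and all guesses of $B$. Nothing is marked, so each price is at least the corresponding cut. Every $M\subseteq Q$ with $|M|\le k$ has price $\lesssim f\delta_Q(M)$. Add the complemented entries as well.

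Next, for each guess $B'$, partition $X'$ by Lemma~\ref{lem:small}. Take the product of the catalogues of the members, and add the weight of the crossing edges, which is $\lesssim fB'$, to every price. The choice over all $B'$ has ratio $\tO(f)$.

Apply this extension first with $k=2f$ and then with $k=f^2$.
\end{proof}

\section{Cheap Sets of Approximately the Right Size}\label{sec:oracle}

Fix $\gamma=(6-\sqrt2)/17+\eps$, with $\eps>0$ small enough that $\gamma<0.3$, and put $g=n^\gamma$. We will use that $\gamma>1/4$ and $\gamma^2>2(1-3\gamma)^2$. The blocks are those of Lemma~\ref{lem:blocks}.

\begin{lemma}\label{lem:oracle}
Given $A\subseteq U$, we can find in polynomial time a set $D$, covered by the blocks, with
\[
|D|\lesssim k,\qquad\out(D)+\sum_T\delta_T(D)\lesssim gB,
\]
such that $|D|_A\gtrsim|M|_A$ for every candidate $M$.
\end{lemma}

Among all sets generated below that meet the two upper bounds, we return one with largest $|D|_A$. So we may fix a candidate $M$ maximizing $m=|M|_A$, assume $m\ge1$, and guess its parameters.

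\subsection{Items and a Sieve}

Put $\theta=4(L+1)$ and $\eta=1/(2\theta)$. Split each block into expanders with respect to $A$, using Lemma~\ref{lem:exp} with parameter $2B/(\eta m)$. Let $N(Y)$ be the set of edges meeting $Y$ that belong to $F$ or cross one of these partitions. Put $R=N(M)$. Then $w(R)\le\bar\beta$ for a known $\bar\beta$ with $B\le\bar\beta\lesssim B$.

If an expander $Q$ has $|Q\setminus M|_A>\eta|Q|_A$, then $|Q\cap M|_A\le m\,\delta_Q(M)/(2B)$. So the other expanders contain at least half of $M\cap A$. Bucket them by $|Q|_A$ and apply Markov's inequality within the best bucket. We obtain $t,p\ge1$ with $pt\gtrsim m$, and $p$ expanders that satisfy
\[
t\le|Q|_A<2t,\qquad|Q\setminus M|_A\le\eta|Q|_A,\qquad\delta_Q(M)\le4B/p,\qquad|Q\cap M|\le4k/p .
\]
Guess $t$ and $p$. In this section an \emph{item} is any expander $u$ with $t\le|u|_A<2t$, and the $p$ items above are \emph{optimal}. For $Y\subseteq u$, define the submodular function
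\[
\base(Y)=\frac{\delta_u(Y)}{4B/p}+\frac{|Y|}{4k/p}+\frac{|u\setminus Y|_A}{\eta|u|_A}.
\]
For optimal $u$ we have $\base(u\cap M)\le3$, and hence $\base(Y\cap M)\le\base(Y)+3$.

It suffices to find between $p/(4L)$ and $2p$ items, with sets $Y_u\subseteq u$ of base at most $\theta$, such that $w(\bigcup_uN(Y_u))\lesssim g\bar\beta$. Indeed, each $Y_u$ contains at least half of $u\cap A$, and $D=\bigcup_uY_u$ satisfies Lemma~\ref{lem:oracle}. Put $c=g\bar\beta/p$, which is our allowance per item.

We now adapt the procedure \textsc{Group} to this setting. Let $r_i=\bar\beta/2^i$. An item \emph{at stage $i$} has a set $Y_u$ with
\[
\base(Y_u)+w(N_u)/r_i\le4(i+1),
\]
where $N_u$ is $N(Y_u)$ minus the edges bought so far. The procedure $\textsc{Sieve}(W,b)$ takes a set $W$ of items at a common stage $i$, and repeats the following while $r_i>c$.
\begin{enumerate}
\item Buy every edge that lies in $N_u$ for at least $|W|r_i/b$ of the remaining items.
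\item For each remaining item, test by submodular minimization whether some subset of $Y_u$ qualifies for stage $i+1$. If so, replace $Y_u$ by that subset. Otherwise the item retires into \emph{class $i$}, and its state is frozen.
\item Increase $i$.
\end{enumerate}
Items that never retire are \emph{cheap}. The index $i$ never exceeds $L$, so every base is at most $\theta$.

\begin{lemma}\label{lem:sieve}
The sieve buys weight $\lesssim b$, and every cheap item has $w(N_u)\le\theta c$. In class $i$, every item has $w(N_u)\le\theta r_i$, and every edge lies in fewer than $|W|r_i/b$ of the sets $N_u$. Each optimal item in class $i$ has $w(R_u)>r_i/2$, where $R_u=N_u\cap N(Y_u\cap M)\subseteq R$.
\end{lemma}
\begin{proof}
Each stage buys weight at most $\theta b$, by counting incidences. If an optimal item had $w(R_u)\le r_{i+1}$, then $Y_u\cap M$ would qualify for stage $i+1$. The remaining claims are immediate.
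\end{proof}

Discard the items that have no set qualifying for stage $0$. No optimal item is discarded. Run the sieve on the others with $b=g\bar\beta$, and call this the \emph{global} run. If at least $p/2$ items are cheap, we are done.

Otherwise some class $I$ contains at least $p/(2L)$ optimal items. Guess it, and write its value of $r_i$ as $\bar\beta/\rho$. From now on $N_u$ and $R_u$ refer to the frozen states of this class. We have $1\le\rho<p/g$, and every edge lies in at most
\[
d=n/(g\rho)
\]
of the sets $N_u$.

A \emph{batch} is a nonempty collection of at most $p$ items of $I$, with sets of base at most $\theta$, whose edges outside the global purchase weigh $\tO(c)$ per item. We will show how to find a batch whenever $I$ has at least $p/(4L)$ optimal items. We can then remove the batch from $I$ and repeat until $p/(4L)$ items have been collected. The global purchase is paid for only once, so this will prove Lemma~\ref{lem:oracle}.

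\subsection{Hair and Backbone Steps}

We first regularize the optimal items, for the analysis only. For a set $S$ of optimal items of $I$, let $j_S(e)$ be the number of $u\in S$ with $e\in R_u$.

\begin{lemma}\label{lem:reg}
There are a set $S$ of $\gtrsim p$ optimal items of $I$ and a number $\ell\lesssim c/g$ such that $\sum_{e\in R_u}w(e)/j_S(e)\le\ell$ for every $u\in S$.
\end{lemma}
\begin{proof}
Let $S_0$ consist of all optimal items of $I$, and put $\ell=2L\bar\beta/|S_0|$. Choose $S\subseteq S_0$ to maximize
\[
\ell|S|-\sum_{e\in R}w(e)\Bigl(1+\frac12+\dots+\frac1{j_S(e)}\Bigr).
\]
The value at $S_0$ is at least $L\bar\beta$, so $|S|\ge|S_0|/2$. Removing $u$ from $S$ cannot increase the value, which is the stated inequality.
\end{proof}

Fix this $S$, and write $j(e)$ for $j_S(e)$. For $W\subseteq I$, let $s(W)=|W\cap S|$, and let $z(W)=s(W)/|W|$ be its \emph{density}.

\begin{lemma}\label{lem:step}
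Given $W\subseteq I$, we can either find a batch or compute polynomially many subsets of $I$. In the second case, if $s(W)\ge1$, one of these subsets $W'$ satisfies one of the following:
\begin{align*}
\text{(hair)}\qquad&s(W')\gtrsim s(W)\,g/p,&&z(W')\gtrsim z(W)\,g;\\
\text{(backbone)}\qquad&s(W')\gtrsim s(W)\,g,&&z(W')\gtrsim z(W)\,g/d.
\end{align*}
\end{lemma}
\begin{proof}
Write $x=|W|$ and $s=s(W)$, and put $W_0=W$. For $a=0,1,\dots$, run $\textsc{Sieve}(W_a,\,c\min\{|W_a|,p\})$, and let $W_{a+1}$ be its set of cheap items. Each run starts afresh from the frozen global states.

If $|W_{a+1}|\ge\min\{|W_a|,p\}/2$ for a nonempty $W_a$, we obtain a batch. Otherwise the sets halve, and become empty within $L$ runs. So some class $C$ of some run $a$ contains $\gtrsim s$ items of $S$. Let $r>c$ be its value of $r_i$. Denote its sets from Lemma~\ref{lem:sieve} by $N'_u$ and $R'_u$, and note that $R'_u\subseteq R_u$. The \emph{degree} of an edge is the number of $u\in C$ whose set $N'_u$ contains it.

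\medskip\noindent\emph{Case 1: $|W_a|>p$.} Every degree is less than $xr/(cp)=xr/(g\bar\beta)$. The sets $R'_u$ for $u\in C\cap S$ each weigh more than $r/2$, and they lie in $R$. So some edge belongs to $\gtrsim sr/\bar\beta$ of them. Let $W'$ consist of the items $u\in C$ for which $N'_u$ contains this edge. Since $r/\bar\beta>g/p$, this is a hair step.

\medskip\noindent\emph{Case 2: $|W_a|\le p$.} Every degree is less than $r/c$. By Lemma~\ref{lem:reg}, the edges of $R_u$ with $j(e)<c/(4\ell)$ weigh at most $c/4$ for each $u\in S$. So for every $u\in C\cap S$, the set $R'_u$ contains weight at least $r/4$ of edges with $j(e)\ge c/(4\ell)\gtrsim g$.

Bucket these incidences by the degree of the edge and by $j(e)$. We obtain powers of two $\mu<r/c$ and $j\gtrsim g$ with the following property. Let $E_1$ be the set of edges of degree in $[\mu,2\mu)$, and let $E_2$ be the set of $e\in E_1\cap R$ with $j(e)\in[j,2j)$. Then
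\[
w(E_1)\le\theta xr/\mu,\qquad w(E_2)\gtrsim sr/\mu\ge sc .
\]

For $u\in S$, put $\omega_u=w(R_u\cap E_2)$. Then $\sum_u\omega_u\ge jw(E_2)$, and Lemma~\ref{lem:reg} gives $\omega_u\le2j\ell$. Sorting these numbers, we find $0<\omega\le2j\ell$ such that at least $jw(E_2)/(L\omega)$ of them are at least $\omega$. Let
\[
W'=\{u\in I:\ w(N_u\cap E_1)\ge\omega\}.
\]
Then $|W'|\le d\,w(E_1)/\omega$ and $s(W')\ge jw(E_2)/(L\omega)$. It follows that
\[
s(W')\gtrsim\frac{w(E_2)}{\ell}\gtrsim sg,\qquad
z(W')\gtrsim\frac jd\cdot\frac{w(E_2)}{w(E_1)}\gtrsim\frac gd\cdot\frac sx .
\]
This is a backbone step.

\medskip
The algorithm lists $W'$ for every class and every edge. It also lists, for every class and every $\mu$, all prefixes of $I$ sorted by decreasing $w(N_u\cap E_1)$. None of this requires knowing $S$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:oracle}]
Start from each set $\{u\in I:e\in N_u\}$, and apply Lemma~\ref{lem:step} recursively to a constant depth, depending on $\eps$. We claim that this finds a batch. Suppose it does not.

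Some edge belongs to $R_u$ for $\gtrsim p/\rho$ items of $S$. Its starting set has size at most $d$. Follow the sequence of hair and backbone steps that Lemma~\ref{lem:step} guarantees from this set. Write
\[
\sigma=\log_ns(W),\quad\zeta=\log_nz(W),\quad\kappa=\log_n(p/g),\quad\varrho=\log_n\rho,\quad\Delta=1-2\gamma-\varrho .
\]
We always have $0\le\sigma\le\kappa+\gamma$ and $-1\le\zeta\le0$, and also $0\le\kappa\le1$. The estimates below hold up to additive errors of $O(\log\log n/\log n)$.

Initially $\sigma\ge\kappa+\gamma-\varrho$ and $\zeta\ge\kappa+2\gamma-1$. A hair step changes $(\sigma,\zeta)$ by at least $(-\kappa,\gamma)$, and a backbone step changes it by at least $(\gamma,-\Delta)$.

We first show that $\kappa\Delta\le2(1-3\gamma)^2$. We may assume $\Delta>0$. There are four possibilities for the first two steps.
\begin{itemize}
\item Two hair steps would give $\zeta\ge4\gamma-1>0$, which is impossible.
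\item Two backbone steps would give $\sigma-(\kappa+\gamma)\ge2\gamma-\varrho>4\gamma-1>0$, which is also impossible.
\item For hair followed by backbone, $\zeta\le0$ after the first step gives $\kappa\le1-3\gamma$. Then $\sigma\le\kappa+\gamma$ after the second gives $\varrho\ge\gamma-\kappa$. So $\Delta\le1-3\gamma+\kappa\le2(1-3\gamma)$.
\item For backbone followed by hair, $\sigma\le\kappa+\gamma$ after the first step gives $\varrho\ge\gamma$, so $\Delta\le1-3\gamma$. Then $\zeta\le0$ after the second gives $\kappa\le1-3\gamma+\Delta\le2(1-3\gamma)$.
\end{itemize}

Now consider $\Psi=\gamma\sigma+\kappa\zeta$, which lies in $[-1,1]$. A hair step does not decrease it. A backbone step increases it by at least
\[
\gamma^2-\kappa\Delta\ge\gamma^2-2(1-3\gamma)^2,
\]
which is a positive constant. Because of the range of $\zeta$, there are never four consecutive hair steps. So for large $n$, the value of $\Psi$ exceeds $1$ after a constant number of steps. This is a contradiction.
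\end{proof}

\section{Achieving the Exact Size}\label{sec:exact}

The following lemma says that small pieces are nearly interchangeable.

\begin{lemma}\label{lem:prox}
Let $a_i,b_i\in[0,h]$ be integers with $\sum_ib_i\ge\sum_ia_i$. We can choose $x_i\in\{0,a_i,b_i\}$ with $\sum_ix_i=\sum_ia_i$, using the option $a_i$ for at most $2h$ indices.
\end{lemma}
\begin{proof}
Replace numbers $b_i$ by $0$, one at a time, until $y=\sum_i(a_i-b_i)$ lies in $[0,h)$. Order the differences $a_i-b_i$ as follows. While both kinds remain, take a positive one if the running sum is at most $0$, and a nonpositive one otherwise. Then append the rest. All prefix sums lie in $(-h,h]$.

Whenever two prefix sums coincide, delete the terms between them. At most $2h$ terms survive, and they still sum to $y$. Use $a_i$ for these indices, and the current $b_i$ for the others.
\end{proof}

From now on let $h=f=n^{1/4}$ and $k=n^{3/4}$. The conditions of Section~\ref{sec:cat} hold for every $U\subseteq V$, and Lemma~\ref{lem:cube} supplies the hypothesis of Lemma~\ref{lem:marked}.

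It remains to replace the marked vertices of a cheap entry by vertices whose edges we can afford. The difficulty is that the replacements must avoid the rest of the entry. We show that if too few replacements are available, then we can instead pay for half of the marked vertices of the optimum.

\begin{lemma}\label{lem:exact}
Given $U$, $B$ and an integer $a\le k$, suppose that some candidate $M$ has size $a$. Then we can find a set of exactly $a$ vertices of $U$ whose cut in $H[U]$ is $\lesssim gB$.
\end{lemma}
\begin{proof}
We buy edges as we go. A set covered by the blocks is \emph{secured} if we have bought all edges of $F\cup G$ that meet it, and all edges inside parts that it cuts. Securing a set costs at most its $\inn$ plus its $\out$. Secured sets are closed under union, intersection and difference, and they cut only edges that have been bought.

Let $(M,Z^*,c^*)$ be the entry given by Lemma~\ref{lem:marked}. Let $c_0\lesssim fB$ be the known upper bound on $c^*$, and let $k_0\lesssim fh$ be the known upper bound on the number of light vertices in $Z^*$. We maintain a secured set $\Phi$, initially empty, and proceed in rounds.

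\medskip\noindent\emph{Choosing an entry.}
Among the entries $(S,Z,c)$ with $|S|=a$ and $c\le c_0$, find one that minimizes $m=|Z\setminus\Phi|$. This is a dynamic program with two counters. We have $m\le|Z^*\setminus\Phi|$.

Buy the edges counted by $\inn(S)$ and $\out(S\setminus Z)$. Put $Z'=Z\setminus\Phi$ and $S'=S\setminus Z'$. By the first property in Lemma~\ref{lem:marked}, the set $S'=(S\setminus Z)\cup(Z\cap\Phi)$ is secured. Likewise each $Z'\cap P$ is secured except for the edges of $F$ that meet it, which weigh at most $\beta$. If $m=0$, return $S$.

\medskip\noindent\emph{Finding replacements.}
Start with $D=\emptyset$. Perform the following step for each of two kinds of vertices: those in small parts, and light ones.

Let $A$ consist of the vertices of that kind outside $S'\cup\Phi\cup D$. Obtain $D_1$ from Lemma~\ref{lem:oracle} and secure it. By~\eqref{eq:in}, this costs $\lesssim gB$. For the first kind, choose all vertices of $D_1\cap A$. For the second kind, choose $\min\{k_0,|D_1\cap A|\}$ of them. For each chosen $v$, with part $P$, buy $\partial_P(Y_v)$ and add $(D_1\cap Y_v)\setminus S'$ to $D$. These purchases cost at most $k_0\tau\lesssim fB$, and $D$ stays secured.

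The step adds $\gtrsim|Z^*\cap A|$ new vertices to $D$. So after polylogarithmically many repetitions for each kind, one of the following holds:
\[
|D|\ge m\qquad\text{or}\qquad|Z^*\setminus(S'\cup\Phi\cup D)|<m/2 .
\]

If $|D|<m$, replace $\Phi$ by $S'\cup\Phi\cup D$ and start a new round. This halves $|Z^*\setminus\Phi|$, so it happens at most $L$ times.

\medskip\noindent\emph{Correcting the size.}
Suppose that $|D|\ge m$. Partition $Z'\cup D$ into \emph{regions}. These are the nonempty sets $Z'\cap P$, and the pieces of $D\setminus Z'$ obtained by assigning each vertex to the first chosen $Y_v$ that contains it. Every region $\Omega_i$ has at most $h$ vertices and avoids $S'$, and $\Omega_i\cap D$ is secured.

Apply Lemma~\ref{lem:prox} with $a_i=|\Omega_i\cap Z'|$ and $b_i=|\Omega_i\cap D|$. From each region take $\emptyset$, $\Omega_i\cap Z'$ or $\Omega_i\cap D$, as the lemma indicates. Together with $S'$, these sets have exactly $|S'|+m=a$ vertices. At most $2h$ of them are not yet secured, and securing those costs at most $2h\beta\lesssim fB$.

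Each round costs $\lesssim gB$, and there are at most $L+1$ rounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $M$ be an optimal set of size $s$. Guess $B_0\in[\delta_V(M),2\delta_V(M)]$, and partition $V$ by Lemma~\ref{lem:small}. The crossing edges weigh $\lesssim n^{1/4}B_0$.

For every member $U$ and every $a\le k$, run Lemma~\ref{lem:exact} with all guesses of $B$, discarding the runs that fail. List the resulting sets and their complements in $U$. One of $U\cap M$ and $U\setminus M$ has size at most $k$. So the list for $U$ contains a set of size $|U\cap M|$ whose cut in $H[U]$ is $\lesssim g\,\delta_U(M)$.

By dynamic programming, choose one set from each list so that the total size is $s$ and the sum of the cuts is smallest. Their union has cut
\[
\lesssim n^{1/4}B_0+g\sum_U\delta_U(M)\lesssim g\,\delta_V(M).
\]
Running the algorithm with $\eps/2$ in place of $\eps$ absorbs the logarithmic factors.
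\end{proof}

Theorem~\ref{thm:bis} is the case $s=\lfloor n/2\rfloor$.

\section{Open Problems}\label{sec:open}

The main question is whether the exponent $(6-\sqrt2)/17$ can be lowered to $1/4$ in polynomial time. Section~\ref{sec:exact} uses Lemma~\ref{lem:oracle} only through its statement, so it would suffice to prove that lemma with $g=n^{1/4+\eps}$. Our analysis loses in the backbone step, where an edge that is shared by few optimal items may be shared by many other items.

The degree of our running time grows as $\eps$ decreases, and it would be interesting to find a faster algorithm. It is also natural to ask whether these methods apply to Minimum Vertex Bisection. The standard reduction to hypergraphs adds a vertex for every edge of the graph, so our bound does not improve on~\cite{RSS} for that problem.

\end{document}
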